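\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\Yt}{\widetilde{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
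\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\newtheorem{question}{Question}

\title{Multiplicative decomposition for the Hitchin system\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a curve in characteristic $p$, we construct a multiplication by $p$ map on the relative Chow motive of the Hitchin system which respects the cup product over the whole Hitchin base. When $p$ exceeds an explicit bound, we deduce that the Hitchin system of any rank has a multiplicative motivic decomposition with homogeneous Chern classes. This proves the analogue in large characteristic of a conjecture from the work of Bae, Maulik, Shen and Yin. The conjecture over $\mathbb C$ is not proved here.
\end{abstract}

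\tableofcontents

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g\ge2$ over an algebraically closed field $k$. Fix a rank $n\ge1$. For $d$ coprime to $n$, let
\[
f:M_d\to B=\bigoplus_{i=1}^nH^0(C,\omega_C^{i})
\]
be the Hitchin system on the moduli space of stable Higgs bundles of rank $n$ and degree $d$. Both $B$ and the fibers of $f$ have dimension $N=n^2(g-1)+1$. One expects $f$ to share two properties of an abelian scheme \cite{Bea86,DM91}:
\begin{enumerate}[label=(\roman*)]
\item The relative Chow motive has a decomposition lifting the decomposition theorem.
\item This decomposition can be chosen to be compatible with the cup product.
\end{enumerate}
Over $\mathbb C$, property (i) is a theorem of Maulik--Shen--Yin \cite{MSY24}, and (ii) is a conjecture; see \cite[\S0.1]{MSY24} and \cite{BMSY26}. A version for all Lagrangian fibrations, which includes a condition on Chern classes, is proposed after \cite[Conjecture 3.11]{MSY26}.

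Several weaker forms of (ii) are known. The perverse filtration on $H^*(M_d)$ has a multiplicative splitting, by $P=W$ \cite{MS24,HMMS} and \cite{She17}. The motivic perverse \emph{filtration} is multiplicative over the locus of integral spectral curves \cite{MSY25}. The question for constructible sheaves is studied in \cite{MD26}. For Chow motives, elliptic $K3$ surfaces are treated in \cite{BMSY26}, where it is also shown that (ii) can fail for non-Lagrangian families of nodal curves. We are not aware of a published proof of (ii) for any $n\ge2$, in any characteristic.

Here we prove (i) and (ii) in every rank, over all of $B$, when $k$ has large positive characteristic. Frobenius is essential to the argument, and it does not settle the original conjecture over $\mathbb C$.

\subsection{The multiplicative decomposition}

We use the relative correspondences of Corti--Hanamura \cite{CH00}. The cup product is the correspondence given by the small diagonal $\Delta^{\rm sm}\subset M_d\times_BM_d\times_BM_d$.

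\begin{theoremintro}\label{thm:main}
Suppose that $k$ has characteristic $p>2N+1$. There are orthogonal projectors
\[
\p_0,\dots,\p_{2N}\in\CH_{2N}(M_d\times_BM_d),\qquad \sum_i\p_i=[\Delta],\qquad \p_i^t=\p_{2N-i},
\]
with the following properties, where $\h_i=(M_d,\p_i,0)$.
\begin{enumerate}[label=(\alph*)]
\item The $\ell$-adic realization of $\h_i$ is ${}^{\mathrm p}\mathcal H^{N+i}(Rf_*\Ql)[-N-i]$.
\item The decomposition is multiplicative:
\[
\p_l\circ[\Delta^{\rm sm}]\circ(\p_i\times\p_j)=0\qquad\text{whenever } l\ne i+j.
\]
\item For every $j$, we have $c_j(T_{M_d})\in\CH^j(\h_j)$.
\end{enumerate}
\end{theoremintro}

By base change, the motivic cohomology ring of $M_d\times_BS$ acquires an additional grading for every $B$-scheme $S$. This applies to $\CH^*(M_d)$, and to the fibers over reducible and non-reduced spectral curves.

\subsection{Multiplication by \texorpdfstring{$p$}{p}}

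On an abelian scheme, (ii) holds because multiplication by an integer is a morphism. On a degenerating family it is only a rational map. It still defines a relative correspondence, and Bae--Feusi--Iribar L\'opez--Molcho \cite{BFIM26} decompose the motive of a toroidal family of torus rank at most one into eigenspaces of this correspondence. Their decomposition is not multiplicative. Our second result shows that, for the Hitchin system in characteristic $p$, multiplication by $p$ has an extension that does respect products. We write $\h(M_d)$ for the relative motive over $B$.

\begin{theoremintro}\label{thm:mult}
Suppose that $k$ has characteristic $p>n$. There is a morphism of algebra objects
\[
\Phi_d:\h(M_{pd})\to\h(M_d)
\]
which is a $p$-multiplication in the sense of Definition \ref{def:mult}. It sends $c_j(T_{M_{pd}})$ to $p^jc_j(T_{M_d})$.
\end{theoremintro}

De Cataldo--Zhang \cite{dCZ22} used non-abelian Hodge theory in characteristic $p$ to compare the cohomology rings of $M_d$ and $M_{pd}$, and de Cataldo--Maulik--Shen--Zhang \cite{dCMSZ} applied this comparison to the perverse filtration. Theorem \ref{thm:mult} carries out their construction for relative Chow motives.

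\subsection{Nilpotence}

To obtain projectors from $\Phi_d$, we need polynomial identities modulo rational equivalence. These come from a general statement.

\begin{theoremintro}\label{thm:nil}
Let $X\to B$ be a $\delta$-regular abelian fibration (Definition \ref{def:fib}) over an algebraically closed field of positive characteristic. If $\psi\in\CH_{\dim X}(X\times_BX)$ acts nilpotently on the $\ell$-adic cohomology of every geometric fiber, then $\psi$ is nilpotent.
\end{theoremintro}

The motives of the singular fibers are not assumed to be finite dimensional.

\subsection{Idea of the proofs}

\subsubsection{Sketch of the proof of Theorem \ref{thm:mult}}
Multiplication by $p$ is Frobenius followed by Verschiebung. Frobenius is a morphism on the whole Hitchin system, so only Verschiebung has to be extended. The Hodge moduli space deforms $M_{pd}$ to a moduli space of flat connections. By \cite{Gro16,dCGZ}, the latter is the Frobenius twist of $M_d$, twisted by a torsor. We show that rational motives do not see this torsor. Verschiebung then appears as a limit of isomorphisms, and such a limit respects products. The last principle is the one used by Rie\ss\ \cite{Rie14} for birational hyper-K\"ahler varieties.

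\subsubsection{Sketch of the proof of Theorem \ref{thm:nil}}
A correspondence supported over a subvariety of $B$ factors through the intersection form of a fiber, as in de Cataldo--Migliorini \cite{dCM05}. This form is invariant under translations. By $\delta$-regularity its dimension is at most that of the smallest orbits, and we deduce that it factors through an abelian variety modulo algebraic equivalence. The nilpotence theorems of Kimura \cite{Kim05} and Voevodsky \cite{Voe95} then apply one stratum at a time; compare \cite{Wil17}. The computation of the form is a cycle-theoretic counterpart of the freeness statement in Ng\^o's support theorem \cite[\S7]{Ngo10}.

\subsubsection{Sketch of the proof of Theorem \ref{thm:main}}
Composing the maps $\Phi_d$ gives an algebra endomorphism $\Phi$ of $\h(M_d)$ that extends multiplication by a power $q$ of $p$. We show that its eigenvalues on the $i$-th perverse summand are $q^i$ times algebraic units. This uses integrality and duality, and it needs no knowledge of the supports. By nilpotence, $\Phi$ satisfies a polynomial with such roots, and the $\h_i$ are sums of its generalized eigenspaces.

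\subsection{Future directions}

Flat connections have no algebraic Hitchin map in characteristic zero, so a proof over $\mathbb C$ requires a different construction. Theorem \ref{thm:mult} suggests the following form of the problem.

\begin{question}
Over $\mathbb C$, does $\h(M_d)$ have a $q$-multiplication for some $q>1$?
\end{question}

Apart from the inequality $p>n$, the bound on $p$ is used only to prove $\delta$-regularity. A positive answer to the next question would therefore extend Theorem \ref{thm:main} to all $p>n$.

\begin{question}
Is the Hitchin system $\delta$-regular over all of $B$ whenever $p>n$?
\end{question}

\subsection{Structure of the paper}

In \S\ref{sec:prelim} we recall relative motives and check that the Hitchin system is $\delta$-regular. Theorem \ref{thm:mult} is proved in \S\ref{sec:mult}. In \S\ref{sec:form} we compute the intersection form of a fiber and prove Theorem \ref{thm:nil}. The proof of Theorem \ref{thm:main} is completed in \S\ref{sec:weights}.

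\subsection*{Conventions}
\begin{itemize}
\item From now on $k$ is algebraically closed of characteristic $p>0$, and $\ell\ne p$ is a prime.
\item Chow groups and motives have coefficients in $\QQ$. We write $\tw m=(m)[2m]$.
\item $H^*(-)$ and $H_*(-)$ denote $\Ql$-cohomology and its dual, with Tate twists suppressed.
\item A \emph{unit} is an invertible algebraic integer.
\end{itemize}

\section{Abelian fibrations and their motives}\label{sec:prelim}

\subsection{Relative motives}

Let $\DM(S)$ be the category of Beilinson motives over $S$ \cite{CD19}. For $a:X\to S$, the object $\h(X)=a_*\QQ_X$ is a commutative algebra. If $a$ is smooth, we also write $\sM(X)=a_\#\QQ_X$. We use the following facts.

\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The six operations, localization and continuity hold in $\DM$. Pullback to an \'etale cover is conservative, and pullback from a field to its algebraic closure is faithful on constructible objects. A finite universal homeomorphism induces a monoidal equivalence \cite[\S\S14--15]{CD19}. The $\ell$-adic realization commutes with the six operations \cite[\S7.2]{CD16}.

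\item\label{D2} Let $X,X'$ be projective over a quasi-projective $k$-scheme $S$, with $X'$ smooth over $k$ and equidimensional. Then
\[
\Hom(\h(X),\h(X')\tw m)=\CH_{\dim X'-m}(X\times_SX').
\]
This identification is compatible with restriction to open subsets of $S$, and it embeds the category of \cite{CH00} fully faithfully in $\DM(S)$ \cite{Jin16}. If $Y$ is projective over an algebraically closed field, then $\h(Y)$ is dualizable and $\Hom(\h(Y),\h(Y)^\vee\tw{-m})=\CH_m(Y\times Y)$.

\item\label{D3} Let $P\to S$ be a smooth commutative group scheme of finite type with connected fibers. Then $\sM(P)$ is a finite sum of summands $\mathrm{Sym}^i\sM_1(P)$, on which $[m]$ acts by $m^i$ \cite[Theorem 3.3]{AHPL16}. In particular, $[m]$ induces an automorphism of $\sM(P)$ for $m\neq0$.
\end{enumerate}

If $Q\to S$ is smooth, smooth base change gives
\begin{equation}\label{eq:hom}
\h(Q\times_SX)=\underline{\Hom}(\sM(Q),\h(X)).
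\end{equation}
Hence an action of $P$ on $X$ induces an action $\alpha_X:\sM(P)\otimes\h(X)\to\h(X)$. On a geometric fiber, $v\in H_1(P_x)$ then acts on $H^*(X_x)$ by an operator of degree $-1$.

\subsection{Multiplication maps}

The next notion is due to Ng\^o \cite[\S7.1]{Ngo10}. We do not require a polarization.

\begin{definition}\label{def:fib}
An \emph{abelian fibration} of relative dimension $N$ consists of the following data:
\begin{enumerate}[label=(\alph*)]
\item a projective surjection $f:X\to B$ of smooth irreducible quasi-projective $k$-varieties, whose fibers have pure dimension $N$;
\item a smooth commutative group scheme $P\to B$ of finite type, with connected fibers of dimension $N$;
\item an action of $P$ on $X$ with affine stabilizers, for which the generic fiber is a torsor.
\end{enumerate}
For a point $x\in B$, let $N-\delta(x)$ be the dimension of the largest abelian quotient of the geometric fiber of $P$ at $x$. The fibration is \emph{$\delta$-regular} if $\operatorname{codim}\overline{\{x\}}\ge\delta(x)$ for all $x\in B$.
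\end{definition}

\begin{definition}\label{def:mult}
Let $X,X'$ be projective $B$-schemes with $P$-actions, and let $m\ge1$. A morphism $\Phi:\h(X')\to\h(X)$ is an \emph{$m$-multiplication} if:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} it is a morphism of unital algebras;
\item\label{M2} $\alpha_X\circ(\id\otimes\Phi)=\Phi\circ\alpha_{X'}\circ([m]\otimes\id)$;
\item\label{M3} for every geometric point $x$ of $B$ and every $j$, the transpose $H_{2j}(X_x)\to H_{2j}(X'_x)$ sends the class of a $j$-cycle with integer coefficients to $m^j$ times the class of such a cycle.
\end{enumerate}
\end{definition}

An equivariant isomorphism gives a $1$-multiplication. The composite of an $m$-multiplication and an $m'$-multiplication is an $mm'$-multiplication. By \ref{M2}, on the cohomology of any geometric fiber we have
\begin{equation}\label{eq:v}
v\circ\Phi=m\,\Phi\circ v,\qquad v\in H_1(P_x).
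\end{equation}

\subsection{The Hitchin system}

Let $\Sigma\subset T^*C\times B$ be the family of spectral curves. Let $P\to B$ be the identity component of its relative Picard functor. It parametrizes line bundles of degree zero on every irreducible component of a fiber.

We recall the standard facts that we need; see \cite{Nit91,CL16,dCGZ}. The variety $M_d$ is smooth and irreducible, and $f$ is projective with fibers of pure dimension $N$. The group scheme $P$ is smooth of relative dimension $N$, and it acts on $M_d$ by tensoring spectral sheaves. For $p>n$ the generic spectral curve is smooth, and the generic fiber of $f$ is a torsor under $P$.

The last step in the following proof is the usual bound for Severi varieties; see \cite{dCHM21} for the complex Hitchin system.

\begin{lemma}\label{lem:delta}
If $p>2N+1$, then $(M_d,B,P)$ is a $\delta$-regular abelian fibration.
\end{lemma}

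\begin{proof}
Let $x\in B$, and let $\Gamma_i$ be the normalizations of the reduced components of the geometric spectral curve at $x$. The largest abelian quotient of the geometric fiber of $P$ is $\prod_i\operatorname{Jac}(\Gamma_i)$ \cite[\S9.2]{BLR90}.

Suppose that a line bundle $L$ fixes a spectral sheaf. Pulling this sheaf back to $\Gamma_i$ and removing torsion gives a nonzero vector bundle $V$ of rank at most $n$ with $L\otimes V\cong V$. Taking determinants shows that $L|_{\Gamma_i}$ has order at most $n$. Thus stabilizers have finite image in the abelian quotient, so they are affine.

It remains to prove that
\begin{equation}\label{eq:severi}
\dim\overline{\{x\}}\le\sum_i g(\Gamma_i).
\end{equation}
Over a separable closure of $k(x)$, each reduced component of $\Sigma_x$ is a spectral curve of rank $n_i\le n<p$. It is generically \'etale over $C$, hence geometrically integral. The point $x$ is determined by the corresponding points of the Hitchin bases of ranks $n_i$. Transcendence degree is subadditive, so we may assume that $\Sigma_x$ is geometrically integral.

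The normalization of $\Sigma_x$ over $k(x)$ has arithmetic genus at most $N$. By Tate's theorem \cite{Tat52}, its genus drops by a multiple of $(p-1)/2$ under inseparable extensions. Since $(p-1)/2>N$, there is no drop, and the normalization is smooth. It therefore spreads out to a simultaneous normalization $\Gamma\to U$ over a smooth dense open subset $U\subset\overline{\{x\}}$.

Pull the symplectic form of $T^*C$ back to $\Gamma$. For $u\in U(k)$, contraction with local lifts of a tangent vector defines a linear map $T_uU\to H^0(\Gamma_u,\Omega^1)$. Over the smooth locus of $\Sigma_u$, this is the inclusion of $T_uU$ in the space of normal vector fields, followed by the identification of the normal bundle with $\Omega^1$. So the map is injective, and \eqref{eq:severi} follows.
\end{proof}

\section{The multiplication by \texorpdfstring{$p$}{p} map}\label{sec:mult}

In this section we assume that $p>n$. A prime denotes the Frobenius twist over $k$. Thus $M_d'\to B'$ is the Hitchin system of $C'$, with spectral curve $\Sigma'$ and group scheme $P'$. We write $F_C,F_B,F_M,F_P$ for the relative Frobenius morphisms over $k$.

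\subsection{The Hodge moduli space}

A $t$-connection on a vector bundle $E$ is a $k$-linear map $\nabla:E\to E\otimes\omega_C$ with $\nabla(us)=u\nabla s+t\,s\otimes du$. Its $p$-curvature is a horizontal map $E\to E\otimes F_C^*\omega_{C'}$, whose characteristic polynomial is a point of $B'$.

\begin{theorem}[{\cite{Lan14}, \cite[Proposition 3.1]{dCZ22}}]\label{thm:hodge}
Stable $t$-connections of rank $n$ and degree $pd$ have a quasi-projective moduli space $\X$, which is smooth over $\AA^1_t$. The $p$-curvature defines a proper morphism $\X\to B'\times\AA^1$. Its fiber at $t=0$ is $F_B\circ f:M_{pd}\to B'$.
\end{theorem}

Let $M^{\dR}\to B'$ be the fiber at $t=1$.

The group scheme $P'$ acts on $\X$ over $B'\times\AA^1$, as follows. The $p$-curvature makes $E$ a module over the structure sheaf of a fiber of $\Sigma'$, and $\nabla$ is linear for this structure. So we can tensor $(E,\nabla)$ with a line bundle on that fiber. A line bundle of multidegree zero preserves the ranks and degrees of all $\nabla$-invariant subsheaves, hence it preserves stability.

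At $t=0$ the $p$-curvature is the $p$-th power of the Higgs field. The module structure then comes from the relative Frobenius $\Sigma\to F_B^*\Sigma'$. Consequently $P'$ acts on $M_{pd}$ through the pullback homomorphism
\begin{equation}\label{eq:V}
V:F_B^*P'\to P,\qquad V\circ F_P=[p].
\end{equation}

Let $\cS\to B'$ parametrize pairs $(\cL,\nabla)$ of the following kind. Here $\cL$ is a line bundle of multidegree zero on a fiber of $\Sigma'\times_{C'}C$, and $\nabla$ is a connection along $C$ whose $p$-curvature is the tautological form. These are the very good splittings, in the terminology of \cite{dCGZ}, of the Azumaya algebra of differential operators.

\begin{theorem}[{\cite{Gro16,dCGZ}; see also \cite[Theorem 4.10]{HZ23}}]\label{thm:naht}
The space $\cS$ is a torsor under $P'$. Tensoring $\cL$ with the pullback of a spectral sheaf defines a morphism
\[
\act:\cS\times_{B'}M_d'\to M^{\dR},
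\]
which induces a $P'$-equivariant isomorphism $\cS\times^{P'}M'_d\cong M^{\dR}$.
\end{theorem}

\subsection{Removing the torsor}

\begin{proposition}\label{pro:Theta}
There is a morphism $\Theta:\h(M^{\dR})\to\h(M_d')$ in $\DM(B')$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\Theta$ is an $\sM(P')$-linear morphism of unital algebras;
\item on the cohomology of each geometric fiber, $\Theta$ is the pullback along an isomorphism of the fibers;
\item $\Theta(c_j(T_{M^{\dR}}))=c_j(T_{M_d'})$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $(\cL,\nabla)\in\cS$, the induced connection on $\cL^{\otimes p}$ has zero $p$-curvature. Cartier descent therefore gives a morphism
\[
\mu:\cS\to P',\qquad \mu(a\cdot s)=a^p\cdot\mu(s).
\]
On an \'etale cover of $B'$ trivializing $\cS$, the map $\mu$ is $[p]$ followed by a translation. By \ref{D3} and \ref{D1}, $\sM(\mu)$ is an isomorphism. By \eqref{eq:hom}, so is the algebra morphism $(\mu\times\id)^*$. Define $\Theta$ as the composite
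\[
\h(M^{\dR})\xrightarrow{\ \act^*\ }\h(\cS\times_{B'}M'_d)
\xrightarrow{\ ((\mu\times\id)^*)^{-1}\ }\h(P'\times_{B'}M'_d)
\xrightarrow{\ (0\times\id)^*\ }\h(M'_d).
\]
Let $P'$ act on both products through the factor $M_d'$. All three geometric maps are then equivariant, which proves (a).

Equivalently, $\Theta$ is the map $\sM(\cS)\otimes\h(M^{\dR})\to\h(M'_d)$ induced by $\act$, evaluated on
\[
\sigma=\sM(\mu)^{-1}\circ\sM(0):\QQ\to\sM(\cS).
\]
This description commutes with base change. At a geometric point $x$, the realization of $\sigma$ is an element of degree one in $H_0(\cS_x)$. Since $\cS_x$ is connected, it is the class of any point $s\in\cS_x$. So $\Theta$ acts by pullback along the isomorphism $\act(s,-)$, which proves (b).

Both $\act$ and the projection $\pr:\cS\times_{B'}M_d'\to M'_d$ are $P'$-torsors. Their relative tangent bundles are pulled back from the affine space $B'$, so they have trivial Chern classes. Hence $\act^*c_j(T_{M^{\dR}})=\pr^*c_j(T_{M'_d})$, and (c) follows.
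\end{proof}

\subsection{Specialization}

Put $S=B'\times\AA^1$, with projection $\pi:S\to B'$. Let $i:B'\to S$ be the fiber at $t=0$, and let $j$ be the inclusion of its complement.

\begin{lemma}\label{lem:sp}
Let $L=\pi^*L_0$ with $L_0\in\DM(B')$, and let $u:K\to L$ be any morphism in $\DM(S)$. If $j^*u=0$, then $i^*u=0$.
\end{lemma}

\begin{proof}
By localization, $u$ factors through $i_*i^!L$. It suffices to show that $i^!L\to i^*L$ vanishes. This map factors through the first arrow of the triangle
\[
i^!L\to\pi_*L\to\pi_*j_*j^*L.
\]
By homotopy invariance $\pi_*L=L_0$, and restriction to $t=1$ is a retraction of the second arrow. Hence the first arrow is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Let $L=\h(M_d'\times\AA^1)=\pi^*\h(M'_d)$. The rescaling $\nabla\mapsto t\nabla$ identifies $M^{\dR}\times\Gm$ with $\X|_{\Gm}$. It covers the automorphism of $B'\times\Gm$ that is induced by multiplication by $t^p$ on $T^*C'$. This automorphism also lifts to $M_d'\times\Gm$ and to $P'\times\Gm$, compatibly with the actions. Transporting $\Theta$ along these isomorphisms, we obtain
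\[
\theta^\circ:j^*\h(\X)\to j^*L.
\]
It has the three properties of Proposition \ref{pro:Theta}, with tangent bundles taken relative to $\Gm$.

By \ref{D2}, $\theta^\circ$ is a cycle class. Taking the closure of a representative gives an extension $\theta:\h(\X)\to L$. Set
\[
\theta_0=i^*\theta:\h(M_{pd})\to\h(M'_d)\qquad\text{in }\DM(B').
\]
Compatibility with products, units, the $P'$-action and the classes $c_j(T_{\X/\AA^1})$ is in each case the equality of two morphisms with target a twist of $L$. These equalities hold over $\Gm$. By Lemma \ref{lem:sp}, they hold for $\theta_0$.

We claim that the transpose of $\theta_0$ sends classes of cycles with integer coefficients to classes of such cycles. Let $x$ be a geometric point of $B'$ with values in $K$, and let $W$ be a cycle with integer coefficients on $M'_{d,x}$. Restrict $\X$ to $\{x\}\times\operatorname{Spec}K[[t]]$. On the geometric generic fiber, $\theta$ acts by pullback along an isomorphism $\varphi$ of fibers. After a finite extension of $K[[t]]$, the cycle $\varphi_*W$ is defined over the fraction field. Let $W_0$ be its specialization, which has integer coefficients. By proper base change, a class $\beta\in H^*(\X_{x,0})$ extends uniquely over this family. Writing $\beta_\eta$ for its restriction to the geometric generic fiber, we get
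\[
\langle\theta_0\beta,W\rangle=\langle\varphi^*\beta_\eta,W\rangle=\langle\beta_\eta,\varphi_*W\rangle=\langle\beta,W_0\rangle.
\]
This proves the claim.

Finally, identify $\DM(B)$ with $\DM(B')$ through $F_B$, using \ref{D1}, and define
\[
\Phi_d=F_M^*\circ\theta_0:\h(M_{pd})\to\h(M_d).
\]
Property \ref{M1} is clear. The morphism $F_M$ is equivariant with respect to $F_P$, and $\theta_0$ is $\sM(P')$-linear, so \ref{M2} follows from \eqref{eq:V}. On a geometric fiber $F_M$ is the relative Frobenius, which has degree $p^j$ on every $j$-dimensional subvariety. Together with the claim, this gives \ref{M3}. The bundle $F_M^*T_{M'_d}$ is the pullback of $T_{M_d}$ by the absolute Frobenius, so its $j$-th Chern class is $p^jc_j(T_{M_d})$.
\end{proof}

\section{The intersection form of a fiber}\label{sec:form}

In this section and in \S\ref{sec:eig}, $(X,B,P)$ is any $\delta$-regular abelian fibration of relative dimension $N$, and $\h=\h(X)$.

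\subsection{Definition and invariance}

The fundamental class of $X$ gives a trace $\tr:\h\to\QQ_B\tw{-N}$. Since $X$ and $B$ are smooth, the product followed by the trace induces an isomorphism
\begin{equation}\label{eq:dual}
\h\cong\underline{\Hom}(\h,\QQ_B\tw{-N}).
\end{equation}

Fix a point $x\in B$, not necessarily closed. Let $Z$ be its closure, $c=\operatorname{codim}Z$ and $\delta=\delta(x)$, so that $c\ge\delta$. Let $K$ be an algebraic closure of $k(x)$, and put $Y=X_K$. We write $x^*$ and $x^!$ for the two restrictions to $Z$, followed by pullback to $K$. By \eqref{eq:dual} and purity on the smooth locus of $Z$,
\[
x^*\h=\h(Y),\qquad x^!\h=\h(Y)^\vee\tw{-N-c}.
\]

\begin{definition}
The \emph{intersection form} at $x$ is the natural morphism $\iota:x^!\h\to x^*\h$. We also regard it as a motivic cohomology class in $H^{2(N+c)}(Y\times Y,\QQ(N+c))$. The image of its realization is denoted by $I_x\subset H^*(Y)$.
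\end{definition}

Every endomorphism of $\h$ commutes with $\iota$, and hence preserves $I_x$.

\begin{lemma}\label{lem:inv}
For the diagonal action of $P_K$ on $Y\times Y$, we have $\act^*\iota=\pr^*\iota$ on $P_K\times Y\times Y$. In particular, $I_x$ is stable under $H_1(P_K)$.
\end{lemma}

\begin{proof}
Choose a smooth dense open subset $U\subset Z$ over which $\h$ is dualizable. The construction above gives a class on $X_U\times_UX_U$ that restricts to $\iota$. The formation of this class commutes with smooth base change on $B$, and automorphisms of the family preserve it. Apply this to the base change $P\to B$ and to the automorphism $(a,y)\mapsto(a,ay)$ of $P\times_BX$ over $P$. This proves the first statement.

Taking the K\"unneth component along $H^1(P_K)$ gives $(v\otimes1+1\otimes v)\iota=0$ for $v\in H_1(P_K)$. This implies the second statement.
\end{proof}

\subsection{Equivariant alterations}

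The unipotent part of $P_K$ is killed by a power of $p$. So $G=[p^e]P_K$ is a semi-abelian variety for large $e$, and $P_K/G$ is unipotent. Write
\[
1\to T\to G\to A\to1,
\]
where $T$ is a torus and $A$ is an abelian variety of dimension $N-\delta$. Let $Y_1,\dots,Y_r$ be the reduced irreducible components of $Y$. They are stable under $G$.

\begin{lemma}\label{lem:alt}
For each $\alpha$, there are a smooth connected projective $T$-variety $E_\alpha$ of dimension $\delta$ and a $T$-equivariant morphism $E_\alpha\to Y_\alpha$ such that
\[
\Yt_\alpha:=G\times^TE_\alpha\longrightarrow Y_\alpha
\]
is surjective.
\end{lemma}

\begin{proof}
We may replace $Y_\alpha$ by its normalization. Let $T_1$ be the quotient of $T$ that acts faithfully. Choose a $T_1$-equivariant projective embedding of $Y_\alpha$, with coordinates $z_j$ of weights $\chi_j$.

Stabilizers in $G$ are affine, so their reduced identity components lie in $T$. A faithful torus action is generically free. Hence a general $G$-orbit has dimension $\dim A+\dim T_1$. A suitable component $S_0$ of a general linear section of this codimension has $G\cdot S_0$ dense in $Y_\alpha$, and $\dim S_0=\delta-\dim T_1$.

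By \cite{dJ96}, there is a smooth projective alteration $S_1\to S_0$ on which the coordinates $z_j$ that are not identically zero vanish along a strict normal crossings divisor. Let $\overline T_1$ be a smooth projective toric compactification of $T_1$. Consider the rational map
\[
\overline T_1\times S_1\dashrightarrow Y_\alpha,\qquad(t,s)\mapsto[\chi_j(t)z_j(s)].
\]
It is given by monomials with respect to a $T$-stable strict normal crossings divisor. It therefore becomes a morphism after a sequence of blowups along strata \cite{Gow05}. The centers are smooth and $T$-stable, and we let $E_\alpha$ be the result. The image of the projective variety $G\times^TE_\alpha$ contains $G\cdot S_0$, so it is all of $Y_\alpha$.
\end{proof}

Each $\Yt_\alpha$ is smooth and projective of dimension $N$, and is fibered over $A$ with fiber $E_\alpha$. Choose a $T$-fixed point in each $E_\alpha$. Its $G$-orbit is an equivariant section $s_\alpha:A\to\Yt_\alpha$. We write
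\[
\nu:\Yt=\bigsqcup_\alpha\Yt_\alpha\to Y,\qquad s=\bigsqcup_\alpha s_\alpha:\bigsqcup_\alpha A\to\Yt.
\]
The morphism $\nu^*:x^*\h\to\h(\Yt)$ has a dual $\nu_*:\h(\Yt)\tw{-c}\to x^!\h$. Put
\[
\tilde\iota=\nu^*\circ\iota\circ\nu_*=(\nu\times\nu)^*\iota\in\CH^{N+c}(\Yt\times\Yt).
\]

\subsection{Factorization through an abelian variety}

\begin{proposition}\label{pro:form}
If $c>\delta$, then $\tilde\iota$ is algebraically trivial. If $c=\delta$, there is a rational $r\times r$ matrix $\mathsf m$ such that $\tilde\iota$ is algebraically equivalent to $s_*\circ\mathsf m\circ s^*$.
\end{proposition}

\begin{proof}
Consider one component $W=\Yt_\alpha\times\Yt_\beta$, with the diagonal $G$-action. Projection to $A$ through the first factor identifies $W$ with $G\times^TW_0$, where $W_0=E_\alpha\times\Yt_\beta$ has dimension $N+\delta$. The map $u:G\times W_0\to W$ is the pullback of the $T$-torsor $G\to A$.

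The line bundles associated with this torsor come from $\operatorname{Pic}^0(A)$. Localization and homotopy invariance hold for cycles modulo algebraic equivalence; see \cite[Example 10.3.4]{Ful98}. They show that the kernel of $u^*$ is generated by the first Chern classes of these line bundles. Hence $u^*$ is injective modulo algebraic equivalence.

By Lemma \ref{lem:inv},
\[
u^*\tilde\iota=\pr^*(\tilde\iota|_{W_0}),\qquad\tilde\iota|_{W_0}\in\CH_{\delta-c}(W_0).
\]
If $c>\delta$, this class is zero. If $c=\delta$, it is a zero-cycle on the connected variety $W_0$. It is then algebraically equivalent to a rational multiple of the $T$-fixed point $w=(s_\alpha(0),s_\beta(0))$. The orbit of $w$ is $(s_\alpha,s_\beta)(A)$, and its class pulls back under $u$ to $\pr^*[w]$. So $\tilde\iota|_W$ is algebraically equivalent to a rational multiple of this orbit. These multiples are the entries of $\mathsf m$.
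\end{proof}

\subsection{Proof of Theorem \ref{thm:nil}}

We prove a slightly stronger statement.

\begin{theorem}\label{thm:nil2}
If $\psi\in\End(\h)$ acts nilpotently on $I_x$ for every $x\in B$, then $\psi$ is nilpotent.
\end{theorem}

\begin{proof}
Suppose that a power of $\psi$ vanishes outside a nonempty closed subset $Z_1\subset B$; initially $Z_1=B$. By noetherian induction, it is enough to show that a higher power vanishes outside a strictly smaller closed subset. We may replace $\psi$ by the given power. Let $i:Z_1\to B$ be the inclusion, and let $x$ be a generic point of $Z_1$.

By localization, $\psi$ factors through $i_*i^!\h$. Hence $x^*\psi=\iota\circ\gamma$ for some $\gamma:x^*\h\to x^!\h$. The realization of $\iota\gamma$ has image in $I_x$, so it is nilpotent.

By \ref{D2}, $\gamma$ lies in $\CH_{N+c}(Y\times Y)$. Since $\nu$ is proper and surjective, $\gamma=\nu_*\tilde\gamma\nu^*$ for a correspondence $\tilde\gamma$ on $\Yt\times\Yt$. A composite $ab$ is nilpotent if and only if $ba$ is. So $\tilde\iota\tilde\gamma$ has nilpotent realization, and $x^*\psi$ is nilpotent as soon as $\tilde\iota\tilde\gamma$ is.

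If $c>\delta$, then $\tilde\iota\tilde\gamma$ is algebraically trivial. If $c=\delta$, it is algebraically equivalent to $s_*\mathsf m s^*\tilde\gamma$. In that case $\mathsf m s^*\tilde\gamma s_*$ is an endomorphism of a twist of $\h(A)^{\oplus r}$ with nilpotent realization. The motive of an abelian variety is finite dimensional, so this endomorphism is nilpotent by \cite[Proposition 7.5]{Kim05}. In both cases, a power of $\tilde\iota\tilde\gamma$ is algebraically trivial. An algebraically trivial self-correspondence of a smooth projective variety is nilpotent \cite{Voe95}. Hence $x^*\psi^e=0$ for some $e\ge1$.

By \ref{D1}, $i^*\psi^e$ vanishes on a nonempty open subset $U\subset Z_1$. Restrict to the open subset $(B\setminus Z_1)\cup U$ of $B$. There, $\psi^e$ factors through the unit $\h\to i_*i^*\h$, because it vanishes off $Z_1$. The composite of $\psi^e$ with this unit is zero, because $i^*\psi^e=0$. Thus $\psi^{2e}=0$ on this open subset, as required.
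\end{proof}

\section{Weight decomposition}\label{sec:weights}

\subsection{Eigenvalues of a multiplication map}\label{sec:eig}

Let $\Phi\in\End(\h)$ be a $q$-multiplication, with $q>1$.

\begin{lemma}\label{lem:tr}
We have $\tr\circ\Phi=q^{2N}\tr$.
\end{lemma}

\begin{proof}
By \ref{D2}, $\Hom(\h,\QQ_B\tw{-N})=\CH_{\dim X}(X)=\QQ\cdot\tr$. So $\tr\circ\Phi$ is a multiple of $\tr$, and the factor is the eigenvalue of $\Phi$ on $H^{2N}$ of the geometric generic fiber. By $\delta$-regularity, this fiber is a torsor under an abelian variety. Applying in turn the $2N$ elements of a basis of $H_1$ gives an isomorphism $H^{2N}\to H^0$. The result follows from \eqref{eq:v} and $\Phi(1)=1$.
\end{proof}

\begin{proposition}\label{pro:eig}
Let $x\in B$ satisfy $I_x\ne0$. Then $c=\delta$, and $I_x$ lies in degrees $2\delta,\dots,2N$. Every eigenvalue of $\Phi$ on $I_x^m$ is $q^{m-\delta}$ times a unit.
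\end{proposition}

\begin{proof}
We write $I=I_x$ and proceed in four steps.

\emph{Step 1: the structure of $I$.} The group $H^m(Y)$ has weights at most $m$, and the kernel of $\nu^*$ is its part of weights less than $m$; see \cite{Del80} and \cite[Proposition 8.2.5]{Del74}. Dually, the degree $m$ part of the realization of $x^!\h$ has weights at least $m$, and the image of $\nu_*$ is its part of weight $m$. Hence $I^m$ is pure, and $\nu^*$ maps $I$ isomorphically onto the image of $\tilde\iota$.

By Proposition \ref{pro:form}, $I\neq0$ forces $c=\delta$. Since each $s_\alpha$ is a section, $s^*$ is surjective and $s_*$ is injective on cohomology. We obtain isomorphisms
\begin{equation}\label{eq:I}
I^{2\delta+j}\cong H^j(A)\otimes\im(\mathsf m),\qquad0\le j\le2(N-\delta),
\end{equation}
and $I$ vanishes in the other degrees.

By Lemma \ref{lem:inv} and the equivariance of $\nu$ and $s$, the isomorphisms \eqref{eq:I} are compatible with the action of $H_1(G)$. On the exterior algebra $H^*(A)$, this action is contraction through the surjection $H_1(G)\to H_1(A)$. So $H_1(G)\otimes I^{m+1}\to I^m$ is surjective for $2\delta\le m<2N$. By \eqref{eq:v}, we conclude:
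\begin{equation}\label{eq:down}
\text{every eigenvalue on $I^m$ is $q^{m-2N}$ times an eigenvalue on $I^{2N}$.}
\end{equation}

\emph{Step 2: duality.} The isomorphism \eqref{eq:dual} gives a perfect pairing $(\,,\,)$ between the realizations of $x^!\h$ and $x^*\h$, in degrees adding up to $2N+2\delta$. The form $(a,\iota b)$ is graded symmetric, because the product on $\h$ is commutative. It therefore descends to a perfect pairing between $I^{2\delta}$ and $I^{2N}$. By \ref{M1} and Lemma \ref{lem:tr}, $\Phi$ multiplies this pairing by $q^{2N}$. Hence:
\begin{equation}\label{eq:flip}
\text{the eigenvalues on $I^{2N}$ are the numbers $q^{2N}/\lambda$, with $\lambda$ an eigenvalue on $I^{2\delta}$.}
\end{equation}

\emph{Step 3: integrality.} Let $\Lambda\subset(I^{2\delta})^\vee$ be the image of the group of $\delta$-cycles on $Y$ with integer coefficients. By \eqref{eq:I}, the images of the cycles $\nu_*[E_\alpha]$ span $(I^{2\delta})^\vee$. We claim that $\Lambda$ is finitely generated.

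The space $I^{2\delta}$ is spanned by the realizations of the motivic classes
\[
\kappa_\alpha=\iota\nu_*(1_{\Yt_\alpha})\in H^{2\delta}(Y,\QQ(\delta)).
\]
So it suffices to show that, for a fixed $\kappa\in H^{2\delta}(Y,\QQ(\delta))$, the numbers $\langle\kappa,W\rangle$ are rational with bounded denominators as $W$ runs over the $\delta$-dimensional subvarieties of $Y$. Choose a smooth projective alteration of a component of $Y$. It is finite and flat of some degree $e$ over a dense open subset $U$ of that component. The pullback of $\kappa$ is a rational cycle class, say with denominator $D$. If $W$ lies in the component and meets $U$, then $eW$ is the pushforward of a cycle with integer coefficients. Thus $\langle\kappa,W\rangle\in\frac1{eD}\ZZ$. The remaining $W$ lie in a proper closed subset of $Y$, and the claim follows by noetherian induction.

By \ref{M3}, the transpose of $q^{-\delta}\Phi$ preserves $\Lambda$. It therefore satisfies a monic polynomial with integer coefficients. So $\lambda/q^\delta$ is an algebraic integer for every eigenvalue $\lambda$ on $I^{2\delta}$.

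\emph{Step 4: conclusion.} Let $\lambda$ be an eigenvalue on $I^{2\delta}$. By \eqref{eq:down} and \eqref{eq:flip}, there is an eigenvalue $\lambda'$ on $I^{2\delta}$ with $\lambda\lambda'=q^{2\delta}$. By Step 3, $\lambda/q^\delta$ is a unit. Now \eqref{eq:flip} proves the proposition for $m=2N$, and \eqref{eq:down} proves it for all $m$.
\end{proof}

\begin{theorem}\label{thm:general}
There are orthogonal projectors $\p_0,\dots,\p_{2N}\in\QQ[\Phi]$ with sum $\id$ such that, for $\h_i=\im\p_i$:
\begin{enumerate}[label=(\alph*)]
\item $\Phi|_{\h_i}$ is annihilated by a rational polynomial whose roots are $q^i$ times units;
\item the realization of $\h_i$ is a perverse sheaf placed in degree $\dim B+i$;
\item the product $\h_i\otimes\h_j\to\h$ factors through $\h_{i+j}$, where $\h_l=0$ for $l>2N$;
\item $\p_i^t=\p_{2N-i}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the decomposition theorem \cite{BBDG82},
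\[
Rf_*\Ql\cong\bigoplus_{i,Z}\cP_{i,Z}[-\dim B-i],
\]
where the sum is finite and $\cP_{i,Z}$ is a semisimple perverse sheaf with strict support $Z$. Let $x\in B$, with closure of codimension $c$. By the support and cosupport conditions, $x^!\to x^*$ induces zero on the cohomology of $\cP_{i,Z}$ unless $x$ is the generic point of $Z$. In that case it induces an isomorphism. So $I_x=0$ for all but finitely many $x$. If $x$ is the generic point of $Z$, then $I_x^{i+c}$ is the generic stalk of $\cP_{i,Z}$, compatibly with the action of $\Phi$ on perverse cohomology.

By Proposition \ref{pro:eig}, only the indices $0\le i\le2N$ occur, and the eigenvalues of $\Phi$ on $\cP_{i,Z}$ are $q^i$ times units. Let $Q_i\in\QQ[t]$ be the product of the minimal polynomials of these eigenvalues, over all $Z$. All roots of $Q_i$ are $q^i$ times units. Since $q$ is not a unit, the $Q_i$ are pairwise coprime.

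The endomorphism $\prod_iQ_i(\Phi)$ acts nilpotently on every $I_x$. By Theorem \ref{thm:nil2}, we have $\prod_iQ_i(\Phi)^e=0$ for some $e$. The Chinese remainder theorem now gives orthogonal projectors $\p_i\in\QQ[\Phi]$ with sum $\id$ and $Q_i(\Phi)^e\p_i=0$. This proves (a). On $\cP_{j,Z}$, the projector $\p_i$ acts by the identity if $i=j$ and by zero otherwise. This proves (b).

On $\h_i\otimes\h_j$, the endomorphism $\Phi\otimes\Phi$ is annihilated by a rational polynomial $R$ whose roots are products of a root of $Q_i$ and a root of $Q_j$. These roots are $q^{i+j}$ times units. Let $b:\h_i\otimes\h_j\to\h_l$ be a component of the product. By \ref{M1}, $\Phi\circ b=b\circ(\Phi\otimes\Phi)$. Hence
\[
R(\Phi)\circ b=0=Q_l(\Phi)^e\circ b.
\]
If $l\ne i+j$, then $R$ and $Q_l$ are coprime, so $b=0$. This proves (c).

In the same way, Lemma \ref{lem:tr} shows that $\tr$ vanishes on $\h_l$ for $l\ne2N$. By (c), the summands $\h_i$ and $\h_j$ are orthogonal for the duality \eqref{eq:dual} unless $i+j=2N$. This is equivalent to (d).
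\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:delta}, the Hitchin system is a $\delta$-regular abelian fibration. Since $p>n$, there is a power $q=p^a>1$ with $q\equiv1\pmod n$. Tensoring with a line bundle on $C$ gives a $P$-equivariant isomorphism $\tau:M_{qd}\to M_d$ over $B$. By Theorem \ref{thm:mult}, the composite
\[
\Phi=\Phi_d\circ\Phi_{pd}\circ\dots\circ\Phi_{p^{a-1}d}\circ\tau^*\in\End(\h(M_d))
\]
is a $q$-multiplication. Theorem \ref{thm:general} provides projectors $\p_i$, which are relative correspondences by \ref{D2}. They satisfy $\p_i^t=\p_{2N-i}$ and parts (a) and (b) of Theorem \ref{thm:main}.

Finally, Theorem \ref{thm:mult} gives $\Phi(c_j(T_{M_d}))=q^jc_j(T_{M_d})$. For $i\ne j$, the number $q^j$ is not $q^i$ times a unit. Theorem \ref{thm:general}~(a) then implies that $\p_i(c_j(T_{M_d}))=0$, which proves part (c).
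\end{proof}

\end{document}
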